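\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amssymb,hyperref,enumitem}
\setlist[enumerate]{label=\textnormal{(\roman*)}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sol}{\textnormal{sol}}
\newcommand{\src}{\textnormal{src}}
\newcommand{\Mod}{\textnormal{Mod}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim_*}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sign}{sign}
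\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Finite point blowup with prescribed residue]{Existence and uniqueness of finite point blowup with prescribed residue for the critical generalized Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Martel and Pilod constructed solutions of the mass critical gKdV equation which concentrate one soliton at a finite point at the rate $(T-t)^{-2/5}$. We solve the Cauchy problem posed at such a singularity. Fix any finite set of points, any function $u^*$ of class $H^1$ outside these points whose one-sided limits at each of them are opposite and nonzero, and one real number per point. We prove that exactly one $H^1$ solution concentrates a soliton at each point, at comparable scales, with residue $u^*$ and with these numbers as the energies of the bubbles. No smallness, decay or additional regularity is required. Conversely, every solution of this form with the rate $(T-t)^{-2/5}$ is obtained in this way, and so is every solution with this rate and with mass close to that of the ground state. As a consequence, these solutions have a canonical continuation after the blow-up time which preserves mass and energy.
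\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting}
This article is concerned with singularities located at finite points for the critical generalized Korteweg-de Vries equation (gKdV)
\begin{equation}\label{gkdv}
\partial_tu+\partial_x(\partial_x^2u+u^5)=0,\quad (t,x)\in\RR\times\RR .
\end{equation}
The equation is invariant under translations, under the $L^2$ scaling, under $u\mapsto -u$ and under the \emph{reflection} $u(t,x)\mapsto u(-t,-x)$. It conserves
\[
M(u)=\int u^2,\qquad E(u)=\int\en(u),\quad\mbox{where}\quad \en(u)=\frac12(\partial_xu)^2-\frac16u^6 .
\]
By \cite{KPV}, it is locally well-posed in $H^s$ for $s>0$, with an existence time depending only on the norm of the data, continuous dependence and persistence of regularity. Let
\[
Q(x)=\big(3\sech^2(2x)\big)^{\frac14},\qquad Q''+Q^5=Q,\qquad Q_{\la,\sigma}(x)=\la^{-\frac12}Q\Big(\frac{x-\sigma}\la\Big).
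\]
Solutions in $H^1$ with $M(u)<M(Q)$ are global \cite{We}.

\subsection{Bubbling near the ground state mass}
Blowup, in finite or infinite time, was first established in \cite{Me01,MM02b} under the condition
\begin{equation}\label{mass}
M(Q)<M(u)<M(Q)+\delta_1,\qquad 0<\delta_1\ll1 .
\end{equation}
Martel and Merle \cite{MM02} proved that if an $H^1$ solution satisfying \eqref{mass} blows up at time $T$, then for a sign $\iota$ and some functions $\la$, $\sigma$,
\begin{equation}\label{MM}
\la^{\frac12}u(t,\la\,\cdot+\sigma)\rightharpoonup\iota Q\ \mbox{ in $H^1$},\qquad \la\to0,\qquad\la^2\sigma'\to1\qquad\mbox{as $t\uparrow T$.}
\end{equation}
The rate $\|\partial_xu\|_{L^2}\approx(T-t)^{-1}$ is the only one for data close to $Q$ with decay on the right \cite{MMR1}, and it is also the rate of the minimal mass solution \cite{MMR2}. Slowly decaying tails produce the other rates $(T-t)^{-\nu}$ with $\nu>\frac12$ \cite{MMR3,Man}. Solutions with several bubbles were constructed in \cite{CoMa,LY}. In all these examples, the bubbles escape to infinity.

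\subsection{Finite point blowup}
The first singularity at a finite point is due to Martel and Pilod \cite{MP1}. For any $\delta>0$, they constructed an $H^1$ solution of the form $u(t)=Q_{(T-t)^{2/5},\sigma(t)}+r(t)$, where
\begin{equation}\label{MP}
\sigma(t)\to0,\qquad \|r(t)\|_{L^2}\leq\delta,\qquad (T-t)^{\frac25}\|\partial_xr(t)\|_{L^2}\to0 .
\end{equation}
Their ansatz is built on a small step function which is odd and locally constant on each side of the blow-up point. In \cite{MP2}, they obtained the rates $\nu\in(\frac37,\frac12)$ from explicit small residues in $H^1$. They also asked whether every finite point blowup has a residue in $H^1$, and noted that this was open for \eqref{MP}. Both works construct particular one-bubble solutions by compactness. To our knowledge, no uniqueness result and no solution with two finite blow-up points were known.

\subsection{Main results}
Fix $T\in\RR$, $K\geq1$ and $x_1<\dots<x_K$. A solution $u\in\cC([t_0,T),H^1)$ of \eqref{gkdv} is called a \emph{$K$-bubble solution with residue $u^*\in L^2$} if there exist signs $\iota_k$ and functions $\la_k>0$, $\sigma_k$ such that, as $t\uparrow T$,
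\begin{equation}\label{par}
\la_k\to0,\qquad\sigma_k\to x_k,\qquad \la_j/\la_k=O(1)\qquad(1\leq j,k\leq K),
\end{equation}
\begin{equation}\label{res}
r(t):=u(t)-\sum_{k=1}^K\iota_kQ_{\la_k(t),\sigma_k(t)}\to u^*\quad\mbox{in $L^2$.}
\end{equation}
No blow-up rate is assumed. When the limits exist, the \emph{energies of the bubbles} are
\[
e_k(u)=\lim_{l\downarrow0}\,\lim_{t\uparrow T}\int_{|x-x_k|<l}\en(u(t))\,dx .
\]
Let
\[
\cR=\big\{v\in H^1(\RR\setminus\{x_1,\dots,x_K\}) : v(x_k^-)=-v(x_k^+)\neq0\mbox{ for all }k\big\}.
\]
For $v\in\cR$, the energy $E(v)$ is computed with the piecewise derivative.

\begin{theorem}\label{th:1}
\begin{enumerate}
\item \emph{Existence and uniqueness.} For any $u^*\in\cR$ and any $(e_1,\dots,e_K)\in\RR^K$, there exists a $K$-bubble solution $u$ with residue $u^*$ such that $e_k(u)=e_k$ for all $k$. Any two such solutions coincide near $T$.
\item \emph{Asymptotics.} For this solution, $\iota_k=\sign u^*(x_k^-)$ and the parameters can be chosen so that
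\[
\la_k(t)\sim\ell_k(T-t)^{\frac25},\qquad x_k-\sigma_k(t)\sim\frac5{\ell_k^2}(T-t)^{\frac15},\qquad \ell_k=\bigg(\frac{10\,|u^*(x_k^-)|}{\int Q}\bigg)^{\frac25},
\]
\[
\|r(t)\|_{L^\infty}+(T-t)^{\frac15}\|\partial_xr(t)\|_{L^2}=O(1).
\]
Moreover, $M(u)=KM(Q)+M(u^*)$ and $E(u)=E(u^*)+\sum_ke_k$.
\item \emph{Classification.} Let $u$ be any $K$-bubble solution. If its residue does not belong to $H^1(\RR)$, or if $\liminf_{t\uparrow T}(T-t)^{\frac25}\|\partial_xu(t)\|_{L^2}<\infty$, then $u$ is one of the solutions of \textnormal{(i)}.
\end{enumerate}
\end{theorem}

Near the ground state mass, the form of the solution need not be assumed.

\begin{theorem}\label{th:2}
If $\delta_1$ is small enough, then any $H^1$ solution satisfying \eqref{mass} and blowing up at a finite time $T$ with $\|\partial_xu(t)\|_{L^2}=O((T-t)^{-\frac25})$ is one of the solutions of Theorem~\ref{th:1}~\textnormal{(i)} for $K=1$ and some $x_1\in\RR$. In particular, it is determined by $T$, its residue and its energy.
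\end{theorem}

The reflection of a $K$-bubble solution lives on the right of the singular time. We call it an \emph{emerging} $K$-bubble solution, and define its residue and the $e_k$ by limits as $t\downarrow T$.

\begin{corollary}\label{co:3}
Let $u$ be a solution of Theorem~\ref{th:1}~\textnormal{(i)}. There is a unique emerging $K$-bubble solution, defined for $t>T$ close to $T$, with the same points, the same residue and the same $e_k$. It has the same mass, energy and constants $\ell_k$ as $u$, and its bubbles have the opposite signs. Together with $u$, it forms a distributional solution of \eqref{gkdv} across $t=T$.
\end{corollary}

\begin{remark}
The result of \cite{MP1} follows by taking $K=1$ and $u^*$ small in $L^2$ with $u^*(0^-)=\frac1{10}\int Q$. In Theorem~\ref{th:1}, the points, the signs, the constants $\ell_k$, the energy and the mass above $KM(Q)$ are all arbitrary. By Theorem~\ref{th:2}, the solutions \eqref{MP} with $\delta$ small belong to this family. Thus they have a residue and it is not in $H^1$, which answers the question from \cite{MP2} recalled above in the negative.
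\end{remark}

\begin{remark}
We do not prove uniqueness for residues belonging to $H^1(\RR)$, which correspond to faster rates such as those of \cite{MP2}. We do not consider bubbles colliding at one point, nor bubbles with non-comparable scales.
\end{remark}

\subsection{Related results}
For the critical nonlinear Schr\"odinger equation, blowup at $K$ given points goes back to \cite{Me90}, and blowup with a prescribed flat residue to \cite{BW}; see also \cite{MN}. Prescribed residues for other critical models are studied in \cite{JLR,KKO}. The energy also appears as a free parameter in the uniqueness theorem of \cite{RS}. A different continuation for \eqref{gkdv}, by saturation of the nonlinearity, was studied in \cite{Lan}.

\subsection{Sketch of the proof}
Near each bubble, we write the rescaled solution as
\[
Q+aA+bB+a^2D+\eps,
\]
where the odd step $A$, the resonance $B$ and the corrector $D$ are taken from the expansion of \cite{MP1}. We stop at second order, and we do not prescribe the height $a$ of the step. Instead, $a$ is read on the solution itself, in a window located just ahead of the soliton.

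The remainder is then estimated through its derivative $\rho$, in the original variables. An inner estimate bounds $\eps$ by the flux through the window. It combines the virial property of \cite{MM00}, the mixed functional of \cite{MMR1} and exponential weights as in \cite{PW}. An outer estimate, based on Kato's identity \cite{Kato}, bounds this flux by $\eps$. The loop closes when the window is far enough, whatever the sign of $\la'$. Hence one inequality (Proposition~\ref{pr:main}) serves both for the classification (Section~\ref{S:4}) and for the construction (Section~\ref{S:5}), which is by compactness as in \cite{Me90,Ma05,RS,MP1}.

For uniqueness (Section~\ref{S:6}), we first show that two solutions with the same residue have the same centers up to $o(\la)$. We then apply the two linear estimates to their difference. One direction escapes these estimates, and it is controlled by the energies $e_k$.

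\subsection{Notation}
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(\RR)$. Let
\[
\Lambda f=\tfrac12f+yf',\qquad\cL f=-f''+f-5Q^4f,\qquad m_0=\tfrac14\textstyle\int Q .
\]
Let $\cY$ be the space of smooth functions all of whose derivatives are $O((1+|y|)^ne^{-|y|})$ for some $n$, which may depend on the derivative.

Let $L$ be a large universal constant, $N=e^{L/2}$ and $\Omega=(-L-1,L+1)$. Let $\phi_L\in\cC_c^\infty(\Omega)$ be even and equal to $1$ on $[-L,L]$, with derivatives bounded independently of $L$. Let $\zeta_L=\zeta(\cdot-L)$, where $\zeta\in\cC_c^\infty(0,1)$, $\zeta\geq0$ and $\int\zeta=1$. Fix $d\in(0,1]$ such that the intervals $J_k=(x_k-2d,x_k+2d)$ have disjoint closures. Fix $\chi_k\in\cC_c^\infty(J_k)$, with values in $[0,1]$, even about $x_k$ and equal to $1$ for $|x-x_k|\leq d$.

Given $\iota_k$ and $\cC^1$ functions $\la_k,\sigma_k$, we set
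\[
y_k=\frac{x-\sigma_k}{\la_k},\quad\frac{ds_k}{dt}=\frac1{\la_k^3},\quad\mu_k=\la_k^2\la_k',\quad\nu_k=\la_k^2\sigma_k'-1,\quad f^{[k]}(y)=\iota_k\la_k^{\frac12}f(\sigma_k+\la_ky),
\]
and $Y_k=\{y:\sigma_k+\la_ky\in J_k\}$. The index $k$ is dropped when we work near one point. Note that
\[
(\partial_tf+\partial_x^3f)^{[k]}=\la^{-3}\cA f^{[k]},\qquad\cA=\partial_s+\partial_y^3-\partial_y-\mu\Lambda-\nu\partial_y .
\]
For functions on $Y$, let
\[
\|f\|_\sol^2=\int_Y(f^2+f_y^2)e^{-|y|},\quad\|f\|_\src^2=\int_Yf^2e^{\frac{|y|}2},\quad\cT_\pm(f)=\int_{Y\cap\{\pm y>L\}}(f^2+f_y^2)e^{-\frac{|y|-L}2}.
\]

The symbols $C$ and $\lesssim$ refer to universal constants, independent of $L$. The symbols $C_*$ and $\ls$ allow dependence on $L$, on the points and on a bound for the mass. From Section~\ref{S:4} on, they and the symbols $O$, $o$ may also depend on the solutions or data under consideration. Differential identities are derived for smooth solutions and used in integrated form. They extend to $H^1$ solutions by approximation and local smoothing \cite{Kato,KPV}, and the linear estimates extend by density.

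\section{Linear estimates}

\subsection{The linearized operator}
We use the following known facts.

\begin{lemma}\label{le:L}
\begin{enumerate}
\item $\cL Q'=0$, $\cL\Lambda Q=-2Q$ and $(Q,\Lambda Q)=0$. Every even function of $\cY$ is the image by $\cL$ of an even function of $\cY$.
\item There exist an odd function $A$ and an even function $B$ such that $A'\in\cY$, $A(\pm\infty)=\pm1$, $(\cL A)'=-\Lambda Q/m_0$, $B-1\in\cY$ and $\cL B=1$.
\item If $f\in H^1$ is orthogonal to $Q$, $\Lambda Q$ and $y\Lambda Q$, then
\[
(\cL f,f)\gtrsim\|f\|_{H^1}^2,\qquad\cH(f):=\int\big(3f_y^2+f^2-5Q^4f^2+20yQ^3Q'f^2\big)\gtrsim\|f\|_{H^1}^2 .
\]
\end{enumerate}
\end{lemma}

For (i) and the first bound in (iii), see \cite[Lemma 2.1]{MMR1}. For (ii), take $A=-A_1/m_0$ and $B=1+R$ in \cite[Section 2.1]{MP1}. The bound on $\cH$ is the virial property \cite[Proposition 4]{MM00}, in the form obtained by removing the localization in \cite[Lemma 3.4]{MMR1}. Note that $(B,Q)=-\frac12\int\Lambda Q=m_0$.

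Fix $Z_1$ even and $Z_2$ odd in $\cC_c^\infty(-1,1)$ such that $(\Lambda Q,Z_1)=(Q',Z_2)=1$ and $(B,Z_1)=0$. Adding a multiple of $Q'$ to $A$, we assume $(A,Z_2)=0$. Since $yA'$ is odd, (i) provides an even function $D\in\cY$ and a constant $c_1$ such that
\begin{equation}\label{D}
(\cL D)'=10(Q^3A^2)'-\frac{yA'}{m_0}-c_1Q',\qquad(D,Z_1)=0 .
\end{equation}
Indeed, one solves the equation with $c_1=0$ and then adds a multiple of $\Lambda Q$. By parity, $A$, $B$ and $D$ are orthogonal to both $Z_1$ and $Z_2$.

\subsection{The inner estimate}
Let $\|f\|_{H^j_\kappa}=\|e^{\kappa y}f\|_{H^j}$, $L^2_\kappa=H^0_\kappa$ and $I=[s_1,s_2]$. We consider the equation
\begin{equation}\label{lin}
f_s=(\cL f)_y+n_1\Lambda Q+n_2Q'+F,\qquad\vec n=(n_1,n_2)\in L^2(I).
\end{equation}

\begin{lemma}\label{le:weight}
There exists $\kappa\in(0,\frac18]$ such that any solution $f\in\cC(I,L^2_\kappa)\cap L^2(I,H^1_\kappa)$ of \eqref{lin} satisfies
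\[
\int_I\|f\|_{H^1_\kappa}^2\lesssim\|f(s_1)\|_{L^2_\kappa}^2+\int_I\Big(\|F\|_{H^{-1}_\kappa}^2+(f,Q)^2+(f,Z_1)^2+(f,Z_2)^2\Big).
\]
\end{lemma}

\begin{proof}
After conjugation by $e^{\kappa y}$, the symbol of $-\partial_y^3+\partial_y$ has real part $-3\kappa\xi^2-\kappa+\kappa^3$. Hence, for $j=0,1$, the solution of $h_s=-h_{yyy}+h_y+F$ satisfies
\begin{equation}\label{free}
\|h\|_{L^2(I,H^{j+1}_\kappa)}\leq C_\kappa\big(\|h(s_1)\|_{H^j_\kappa}+\|F\|_{L^2(I,H^{j-1}_\kappa)}\big).
\end{equation}
Take $h(s_1)=f(s_1)$. Then $f-h$ solves \eqref{lin} with zero data and with the source $F_1=-(5Q^4h)_y$, which is controlled in $L^2(I,L^2_\kappa)$. Write
\[
f-h=v+\gamma_0Q+\gamma_1\Lambda Q+\gamma_2Q',\qquad v\perp Q,\ \Lambda Q,\ y\Lambda Q .
\]
We have $|\gamma_0|\lesssim|(f,Q)|+\|h\|_{L^2_\kappa}$ and $\gamma_0'=(F_1,Q)/\|Q\|^2$. The function $v$ solves
\[
v_s=(\cL v)_y+P+F_2,\qquad v(s_1)=0,\qquad F_2=F_1-\gamma_0'Q+\gamma_0(\cL Q)',
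\]
where $P(s)$ is a combination of $\Lambda Q$ and $Q'$. By the orthogonality relations, its coefficients are $O(\|v\|_{L^2_\kappa}+\|F_2\|_{L^2_\kappa})$, uniformly in $\kappa$.

Let $\varphi_1=e^{2\kappa y}$ and $\varphi_2=e^{2\kappa y\theta(\kappa y)}$, where $\theta$ is smooth, even, nondecreasing on $\RR_+$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set
\[
\cF=\int\big(v_y^2\varphi_2+v^2\varphi_1-5Q^4v^2\big)=(\cL v,v)+\int v^2(\varphi_1-1)+\int v_y^2(\varphi_2-1).
\]
We compute the contribution of $(\cL v)_y+P$ to the derivative of each of the last three terms. For the first one, it vanishes since $(v,Q)=0$. For the second one, it equals
\[
-2\kappa\int(3v_y^2+v^2-5Q^4v^2)\varphi_1+8\kappa^3\int v^2\varphi_1-20\int Q^3Q'(\varphi_1-1)v^2+2\big(P,(\varphi_1-1)v\big).
\]
Since $(v,y\Lambda Q)=(v,yQ')=0$, we may replace $\varphi_1-1$ by $\varphi_1-1-2\kappa y$ in the last term. Thus this contribution is
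\[
-2\kappa\cH(e^{\kappa y}v)+O(\kappa^2)\big(\|v\|_{H^1_\kappa}^2+\|F_2\|_{L^2_\kappa}^2\big).
\]
For the third term, we obtain $-\int(3v_{yy}^2+v_y^2)\varphi_2'\leq0$, plus errors of the same size. Indeed, $|\varphi_2'''|\lesssim\kappa^3\varphi_1$, and $\varphi_2-1$ is supported in $|y|\geq1/\kappa$, where $Q$ is exponentially small.

The function $e^{\kappa y}v$ satisfies the orthogonality relations up to $O(\kappa\|v\|_{L^2_\kappa})$. By Lemma~\ref{le:L} (iii), for $\kappa$ small and some $c>0$,
\[
\cF_s+c\kappa\|v\|_{H^1_\kappa}^2\leq C_\kappa\|F_2\|_{L^2_\kappa}\big(\|v\|_{H^2_\kappa}+\|F_2\|_{L^2_\kappa}\big).
\]
Since $\varphi_1,\varphi_2\geq e^{-2\kappa|y|}$, the same lemma applied to $e^{-\kappa|y|}v$ gives $\cF\geq0$. Moreover, \eqref{free} with $j=1$ bounds $\|v\|_{L^2H^2_\kappa}$ by $C_\kappa(\|v\|_{L^2H^1_\kappa}+\|F_2\|_{L^2L^2_\kappa})$. We fix $\kappa$ and integrate, to find $\|v\|_{L^2H^1_\kappa}\lesssim\|F_2\|_{L^2L^2_\kappa}$. Finally, $\gamma_1$ and $\gamma_2$ are estimated by taking the scalar product of $f$ with $Z_1$ and $Z_2$.
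\end{proof}

\begin{proposition}\label{pr:inner}
Let $f(s)\in H^1(Y)$, where $Y\supset\Omega$ may depend on $s$. If $f$ solves \eqref{lin} on $I\times\Omega$, then
\begin{align*}
\int_I\|f\|_\sol^2\lesssim{}&e^{2\kappa L}\|f(s_1)\|_{L^2(\Omega)}^2+\int_I\Big(e^{2\kappa L}\cT_+(f)+e^{-2\kappa L}\cT_-(f)+e^{2\kappa L}\|F\|_{L^2(\Omega)}^2\Big)\\
&+\int_I\Big(e^{-L}|\vec n|^2+(f,\phi_LQ)^2+(f,Z_1)^2+(f,Z_2)^2\Big).
\end{align*}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{le:weight} to $\phi_Lf$. The commutator of $\phi_L$ with $\partial_y\cL$ is of order two and supported in $L\leq|y|\leq L+1$. Its contribution in $H^{-1}_\kappa$ is bounded by $e^{\kappa L}\cT_+^{1/2}+e^{-\kappa L}\cT_-^{1/2}$. The term $(1-\phi_L)(n_1\Lambda Q+n_2Q')$ is $O(e^{-L/2}|\vec n|)$ in $L^2_\kappa$. The part of $\|f\|_\sol^2$ coming from $|y|>L$ is at most $e^{-L}(\cT_++\cT_-)$.
\end{proof}

\subsection{The outer estimate}
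Let $\psi(y)=(1+e^{-y/2})^{-1}$, so that $|\psi'''|\leq\frac14\psi'$. Define
\[
\psi_L(y)=N\psi(y-L)+\frac1L\int_0^L\psi(y+\tau)\,d\tau,\qquad\cK(f)=\int(f^2+f_y^2)\psi_L',
\]
where the last integral is taken over the domain of $f$. One checks directly that
\begin{equation}\label{psi}
0<\psi_L\leq N+1,\qquad|\psi_L'''|\leq\tfrac14\psi_L',\qquad(1+\psi_L)^2\lesssim e^{\frac{|y|}2}\psi_L',\qquad\psi_L'\ls e^{-\frac{|y|}2},
\end{equation}
\begin{equation}\label{KT}
\|f\|_\sol^2+N\cT_+(f)+L^{-1}\cT_-(f)+L^{-1}\|f\|_{H^1(\Omega)}^2\lesssim\cK(f).
\end{equation}
As $\kappa\leq\frac18$, it follows that
\begin{equation}\label{gain}
e^{2\kappa L}\cT_+(f)+e^{-2\kappa L}\cT_-(f)\lesssim Le^{-2\kappa L}\cK(f).
\end{equation}
Moreover, $\int_{-\infty}^y\psi_L'\lesssim L\psi_L'(y)$ for $y\leq L+1$ and $\int_y^\infty\psi_L'\lesssim\psi_L'(y)$ for $y\geq L$. Thus Hardy's inequality gives
\begin{equation}\label{hardy}
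\cK(f)\lesssim L^2\int f_y^2\psi_L'\qquad\mbox{if $f$ vanishes at some point of $[L,L+1]$.}
\end{equation}
We call a function $\Phi$ \emph{admissible} if $1\leq\Phi\leq2$, $\frac18\sech x\leq\Phi'\leq1$ and $|\Phi'''|\leq1$. We then set
\[
\Theta(t,x)=\Phi(x)+\sum_kN^k\psi_L(y_k),\qquad\Gamma(t)=\sum_k\big(\la_k^{-2}+\la_k^{-3}\mu_k^2\big).
\]

\begin{proposition}\label{pr:outer}
Assume that $\la_k$, $|\sigma_k-x_k|$ and $|\nu_k|$ are small enough. Let $z$ solve $z_t+z_{xxx}=F_0+\sum_kF_k$, where $F_k^{[k]}=\la_k^{-3}(\partial_yf_k+h_k)$ and $f_k,h_k$ are supported in $Y_k$. Then
\begin{multline}\label{outer}
\frac d{dt}\int z^2\Theta+3\int z_x^2\Phi'+\frac14\sum_k\frac{N^k}{\la_k^3}\cK(z^{[k]})\\
\leq2\int F_0z\Theta+C\sum_k\frac{N^k}{\la_k^3}\big(\|f_k\|_\src^2+\|h_k\|_\src^2\big)+C_*\Gamma\|z\|^2 .
\end{multline}
If $F_0=\partial_xf_0$, then
\begin{equation}\label{f0}
2\Big|\int F_0z\Theta\Big|\leq\int z_x^2\Phi'+C_*\int\frac{f_0^2}{\Phi'}+C_*\Gamma\|z\|^2 .
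\end{equation}
\end{proposition}

\begin{proof}
Kato's identity reads
\[
\frac d{dt}\int z^2\Theta=-3\int z_x^2\Theta_x+\int z^2(\Theta_{xxx}+\Theta_t)+2\int(z_t+z_{xxx})z\Theta .
\]
We have $\partial_t\psi_L(y_k)=-\la_k^{-3}(1+\nu_k+\mu_ky_k)\psi_L'(y_k)$ and $|\mu y|\leq\frac18+2\mu^2y^2$. By \eqref{psi}, the weight $\psi_L(y_k)$ contributes at most $-\frac12\la_k^{-3}\cK(z^{[k]})+C_*\la_k^{-3}\mu_k^2\|z\|^2$ to the first two terms. Since the points are ordered, on $J_k$ we have $\Theta+\la_k|\Theta_x|\lesssim N^k(1+\psi_L(y_k))$. The term $F_k$ is then estimated by one integration by parts, the Cauchy-Schwarz inequality and the third bound in \eqref{psi}. For \eqref{f0}, integrate by parts and use $\Theta\ls1$ and $\Theta_x^2\ls\Gamma$.
\end{proof}

\section{Modulation close to the blow-up profile}

\subsection{The decomposition}
Let $\delta>0$ be small compared with all the starred constants of this section. From now on, we set
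\[
r=u-\sum_k\iota_k\chi_kQ_{\la_k,\sigma_k},\qquad q_k=u^{[k]}-Q\quad\mbox{on $Y_k$.}
\]
This function $r$ differs from the one in \eqref{res} by an exponentially small term. We say that a solution $u$ is \emph{in the bubbling regime} on a time interval of length at most $1$ if, for some $\cC^1$ parameters and all $k$,
\begin{equation}\label{regime}
(q_k,Z_1)=(q_k,Z_2)=0,\qquad\la_k+|\sigma_k-x_k|+\la_k\|r_x\|+\la_k^{\frac12}\|r\|_{L^\infty}\leq\delta .
\end{equation}
As usual, the orthogonality relations are achieved and propagated by the implicit function theorem as long as $q_k$ is locally small.

Where $\chi_k\neq1$, we have $|y_k|\geq d/(2\la_k)$, so that any function of $\cY$ is $O(\la_k^{20}e^{-3|y_k|/4})$ there. All the errors created by the cut-off functions $\chi_k$ in the identities below contain such a factor. We call them \emph{negligible} and write $\simeq$ for equality up to negligible terms. For example, $q\simeq r^{[k]}$ on $Y$.

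The equation of $q$ is
\begin{equation}\label{eq:q}
\cA q+(q^5)_y=G:=\mu\Lambda Q+\nu Q'-\partial_y\big((Q+q)^5-Q^5-q^5\big).
\end{equation}
Taking its scalar product with $Z_1$ and $Z_2$, we find
\begin{equation}\label{munu}
(\mu,\nu)=\big((q,\cL Z_1'),(q,\cL Z_2')\big)+\cM(q).
\end{equation}
Here $\cM$ is a fixed map with $\cM(0)=0$ which satisfies, for small $q,\tilde q$ and with norms taken on $(-1,1)$,
\[
|\cM(q)-\cM(\tilde q)|\lesssim\big(\|q\|_{L^\infty}+\|\tilde q\|_{L^\infty}\big)\|q-\tilde q\|_{L^2}.
\]
In particular, $|\mu|+|\nu|+\|G\|_\src\lesssim\|q\|_\sol\lesssim\delta$.

We define the parameters $a$, $b$ by
\begin{equation}\label{ortho}
V=aA+bB+a^2D,\qquad\eps=q-V,\qquad(\eps,\zeta_L)=(\eps,\phi_LQ)=0 .
\end{equation}
The linear part of this system is triangular, with diagonal entries close to $1$ and $m_0$. Hence it has a unique small solution, which is of class $\cC^1$ in time. The quantity $p=|a|+|b|$ satisfies $p\lesssim\delta$ and $p\ls\|q\|_\sol$. Note that $(\eps,Z_1)=(\eps,Z_2)=0$ and that $\eps$ vanishes at some point of $[L,L+1]$. We set
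\begin{gather*}
W=Q+V,\qquad\alpha=\la^{-\frac12}a,\qquad\beta=\la^{-\frac12}b,\qquad\dot a=a_s-\tfrac12\mu a=\la^{\frac72}\alpha',\qquad\dot b=b_s-\tfrac12\mu b=\la^{\frac72}\beta',\\
\vec m=(m_1,m_2)=\Big(\mu-\frac a{m_0},\ \nu-c_1a^2\Big),\qquad\Mod=|\vec m|+|\dot a|+|\dot b|,\qquad\omega=p(a^2+|b|),\\
g=\|\eps\|_\sol+\Mod+\omega+\la^{\frac32}.
\end{gather*}
Using Lemma~\ref{le:L} and \eqref{D}, we compute the error of the profile:
\begin{equation}\label{Psi}
\Psi:=\cA W+(W^5)_y=\dot aA+\dot bB-m_1\Lambda Q-m_2Q'+\Psi_1,
\end{equation}
where
\begin{align*}
\Psi_1={}&-m_1ayA'-\mu byB'+2aa_sD-\mu a^2\Lambda D-\nu V_y\\
&+\partial_y\big(W^5-Q^5-5Q^4V-10a^2Q^3A^2\big).
\end{align*}
Thus $\Psi_1$ is a polynomial in $(a,b,\dot a,\vec m)$ with coefficients in $\cY$, and each of its monomials is $O(p\,\Mod+\omega)$. On $Y$,
\begin{equation}\label{eq:eps}
\cA\eps+\partial_y\big((W+\eps)^5-W^5\big)=-\Psi .
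\end{equation}
Finally, we define $U_k$ by $U_k^{[k]}=W_k$, and we set
\[
\rho=u_x-\sum_k\chi_k\partial_xU_k,\qquad X=1+\|\rho\|^2,\qquad\cK_k=\cK(\rho^{[k]}),\qquad E_k=\int\chi_k\,\en(u).
\]
On $Y$, we have $\eps_y\simeq\la\rho^{[k]}$. By \eqref{KT} and \eqref{hardy},
\begin{equation}\label{epsK}
\|\eps\|_\sol^2\lesssim\cK(\eps)\lesssim L^2\la^2\int\rho^2\psi_L'(y_k)\,dx+\la^3\leq L^2\la^2\cK_k+\la^3 .
\end{equation}

\begin{lemma}\label{le:static}
In the bubbling regime, the following hold.
\begin{enumerate}
\item $\|r\|_{L^\infty}^4+\la^{-2}p^4+\la^{-2}\|\eps\|_\sol^2\ls X$ and $|\vec m|\ls\la X^{\frac12}$.
\item For a universal constant $c_2$,
\begin{equation}\label{energy}
\big|\la^2E_k+m_0(b-c_2a^2)\big|\ls\|\eps\|_\sol+\omega+\la^2X .
\end{equation}
Consequently, $b^2\ls\la^2(X+|E_k|)$ and $\omega^2\ls\la^2p^2(X+|E_k|)$.
\item For any admissible $\Phi$, $|E_k'|\ls\int\rho_x^2\Phi'+(1+\|r\|_{L^\infty}^4)X$.
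\item If $X\leq M_1$ on the whole time interval, there is an admissible $\Phi$ such that $r^4\leq C_*(M_1)\Phi'$ on this interval.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let
\begin{equation}\label{rbar}
\bar r=r-\sum_k\iota_k\chi_k\la_k^{-\frac12}\big(V_k(y_k)-a_k\sign y_k-b_k\big).
\end{equation}
Then $\|\bar r\|\ls1$, and $\bar r_x\simeq\rho$ away from the points $\sigma_k$. Hence $\|\bar r\|_{L^\infty}^4\ls X$. Where $\chi_k=1$, we have $\bar r^{[k]}=a\sign y+b+\eps$. Considering the jump at $y=0$ and the value at a zero of $\eps$, we get $p\lesssim\la^{1/2}\|\bar r\|_{L^\infty}$. The bound on $r$ follows, and the bound on $\eps$ comes from \eqref{epsK}. Last, \eqref{munu} and the equations of $A$ and $B$ give $|\vec m|\lesssim\|\eps\|_\sol+p^2+\|q\|_{L^\infty(Y)}^2$.

(ii) Since $E(Q)=0$ and $Q''+Q^5=Q$,
\[
\la^2E_k\simeq-(q,Q)+\frac12\int\chi_k(q_y^2-5Q^4q^2)+O\Big(\int_YQ|q|^3+\int_Yq^6\Big).
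\]
We insert $q=V+\eps$ and use $(A,Q)=0$, $(B,Q)=m_0$ and $\int_Y(\eps_y^2+q^6)\ls\la^2X$. This proves \eqref{energy}. The consequences follow from (i) and the bound $\la^2(X+|E_k|)\ls1$, which holds by \eqref{regime}.

(iii) A direct computation gives
\begin{equation}\label{flux}
E_k'=\int\Big(-\tfrac12(u_{xx}+u^5)^2-u_{xx}^2+5u^4u_x^2\Big)\chi_k'+\frac12\int u_x^2\chi_k''' .
\end{equation}
On the support of $\chi_k'$, we have $u\simeq r$ and $u_x\simeq\rho$. Moreover, $\int r^{10}\ls\|r\|_{L^\infty}^4X$ by (i).

(iv) For $j\in\mathbb Z$, let $w_j$ be the supremum of $r^4$ over the time interval and over $|x-j|\leq1$. By (i), each $w_j$ is bounded. Let $\theta_j$ be the translate by $j$ of a cut-off function equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $|j|$ large, $r=u$ and $\rho=u_x$ near the support of $\theta_j$, so that the Gagliardo-Nirenberg inequality and Kato's identity give
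\[
w_j\leq C_*(M_1)\sup_t\int u^2\theta_j,\qquad\Big|\frac d{dt}\int u^2\theta_j\Big|\leq C_*(M_1)\int_{|x-j|<2}(r^2+\rho^2).
\]
Hence $\sum_jw_j\leq C_*(M_1)$. We take $\Phi'=\frac18\sech x+c\sum_jw_j\sech(x-j)$ with $c>0$ small.
\end{proof}

\subsection{Energy estimate}
The definition of $\rho$ and \eqref{Psi} give
\begin{multline*}
\rho_t+\rho_{xxx}+(5r^4\rho)_x\simeq-\partial_x\Big(5(u^4-r^4)\rho+5\sum_k\chi_k(u^4-U_k^4)\partial_xU_k\Big)\\
-\sum_k\iota_k\chi_k\la_k^{-\frac92}(\partial_y\Psi_k)(y_k).
\end{multline*}
On $J_k$, we have $u-r=\iota_k\chi_kQ_{\la_k,\sigma_k}$ and $(u-U_k)^{[k]}=\eps_k$. Moreover, $\partial_yW$ and $\partial_y\Psi$ decay exponentially. Therefore, the right-hand side has the form $\sum_kF_k$ of Proposition~\ref{pr:outer}, with
\begin{equation}\label{src}
\|f_k\|_\src+\|h_k\|_\src\lesssim\la_k^{-1}g_k .
\end{equation}

\begin{proposition}\label{pr:main}
Let $u$ be in the bubbling regime on $[t_1,t_2]$, let $\Phi$ be admissible, $\rho_0\in\cC_c^\infty(\RR)$ and $z=\rho-\rho_0$. Then
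\begin{multline*}
\Big[\int z^2\Theta\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\Big(3\int z_x^2\Phi'+\frac1{16}\sum_k\big(\la_k^{-3}\cK_k+\la_k^{-5}g_k^2\big)\Big)dt\\
\leq C_*\sum_k\int_{y_k\in\Omega}\rho^2(t_1)\,dx+\int_{t_1}^{t_2}\Big(10\int r^4\rho\,(z\Theta)_x+C_*\sum_k\la_k^{-5}\omega_k^2+C_*(\rho_0)\Gamma X\Big)dt .
\end{multline*}
\end{proposition}

\begin{proof}
On $\Omega$, equation \eqref{eq:eps} reads
\[
\eps_s=(\cL\eps)_y+m_1\Lambda Q+m_2Q'-\dot aA-\dot bB+F,\qquad\|F\|_{L^2(\Omega)}\leq C_*\delta(\|\eps\|_\sol+\Mod)+C\omega .
\]
We take the scalar product with $Z_1$ and $Z_2$, and then with $\phi_LQ$ and $\zeta_L$, using $\cL Q'=0$ and $(\Lambda Q,Q)=0$. This gives
\[
|\vec m|\lesssim\|\eps\|_\sol+\|F\|_{L^2(\Omega)},\qquad|\dot a|+|\dot b|\lesssim\cT_+(\eps)^{\frac12}+e^{-\frac L2}\big(\cT_-(\eps)^{\frac12}+|\vec m|\big)+\|F\|_{L^2(\Omega)}.
\]
By \eqref{KT}, for $\delta$ small,
\[
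\dot a^2+\dot b^2+\|F\|_{L^2(\Omega)}^2\lesssim N^{-1}\cK(\eps)+\omega^2,\qquad g^2\lesssim\|\eps\|_\sol^2+N^{-1}\cK(\eps)+\omega^2+\la^3 .
\]
We apply Proposition~\ref{pr:inner} to $f=\eps/\la$, with the source $\la^{-1}(F-\dot aA-\dot bB-\mu\eps)$. The three scalar products vanish, and $\|A\|_{L^2(\Omega)}^2+\|B\|_{L^2(\Omega)}^2\lesssim L$. By \eqref{gain}, \eqref{epsK} and the Poincar\'e inequality at time $t_1$,
\begin{multline}\label{inner}
\int_{t_1}^{t_2}\la^{-5}g^2dt\leq CL^3e^{-2\kappa L}\int_{t_1}^{t_2}\la^{-3}\cK_k\,dt\\
+C_*\int_{y\in\Omega}\rho^2(t_1)\,dx+C_*\int_{t_1}^{t_2}\big(\la^{-5}\omega^2+\la^{-2}\big)dt .
\end{multline}
Next, we apply \eqref{outer} to $z$, with $F_0=-(5r^4\rho)_x-\rho_0'''$ and \eqref{src}. Note that $\cK(z^{[k]})\geq\frac12\cK_k-C_*(\rho_0)\la_k$. For each $k$, we obtain $\frac18N^k\la_k^{-3}\cK_k$ on the left-hand side and $CN^k\la_k^{-5}g_k^2$ on the right-hand side, where $C$ is universal. For $L$ large, the result follows from \eqref{inner}.
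\end{proof}

\section{Description of the singularity}\label{S:4}

We consider a solution $u\in\cC([t_0,T),H^1)$ with parameters satisfying \eqref{par} and such that, for some $R\geq0$,
\begin{equation}\label{H}
\lim_{t\uparrow T}\la_1\|r_x\|=0,\qquad\limsup_{t\uparrow T}\|(|r|-R)_+\|\leq\delta_0 .
\end{equation}
The small constant $\delta_0>0$ depends only on $K$, $d$ and a bound for the mass.

\begin{lemma}\label{le:H}
Any $K$-bubble solution satisfies \eqref{H}. If $\delta_1$ is small enough, so does any solution as in Theorem~\ref{th:2}, with $K=1$.
\end{lemma}

\begin{proof}
For a $K$-bubble solution, $\|(|r|-R)_+\|$ converges to $\|(|u^*|-R)_+\|$, which is as small as we wish for $R$ large. In the setting of Theorem~\ref{th:2}, \eqref{MM} shows that $\la\|u_x\|$ is bounded above and below. Thus $\int^T\la^{-2}dt<\infty$ and $\sigma$ has a finite limit. Also, $\|r\|^2\to M(u)-M(Q)<\delta_1$, and we take $R=0$.

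In both cases, $q_k$ is bounded in $L^2$ and tends to $0$ in $L^2_{\rm loc}$. Expanding the conserved energy, and using $Q|q|^5\leq Q^4q^2+q^6$, we obtain $\|r_x\|^2\lesssim\int r^6+o(\la_1^{-2})$. Since
\begin{equation}\label{r6}
\int r^6\lesssim\|r\|_{L^\infty}^4\|(|r|-R)_+\|^2+R^4\|r\|^2
\end{equation}
and $\|r\|_{L^\infty}^4\leq\|r\|^2\|r_x\|^2$, the first condition in \eqref{H} follows.
\end{proof}

Under \eqref{par} and \eqref{H}, $q_k\to0$ in $H^1_{\rm loc}$. By modulation, after changing $\la_k$ and $\sigma_k$ by $o(\la_k)$, the solution is in the bubbling regime near $T$, with $\delta$ arbitrarily small. Conditions \eqref{par} and \eqref{H} are preserved. Since $\sigma_k'\sim\la_k^{-2}$ and $\sigma_k$ converges,
\begin{equation}\label{int}
\int^T\la_k^{-2}dt<\infty .
\end{equation}

\begin{proposition}\label{pr:class}
Assume \eqref{par} and \eqref{H}. Then the following hold as $t\uparrow T$.
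\begin{enumerate}
\item $X$ and $\|r\|_{L^\infty}$ are bounded, and $\int^T\big(\Gamma+\sum_k\la_k^{-5}g_k^2+\int\rho_x^2\sech x\big)dt<\infty$.
\item $r\to u^*$ and $\rho\to\rho^*$ in $L^2$, $\alpha_k\to\alpha_k^*$ and $E_k\to E_k^*$, for some limits. The function $u^*$ belongs to $H^1(\RR\setminus\{x_1,\dots,x_K\})$, its derivative is $\rho^*$, and
\[
u^*(x_k^\pm)=\pm\iota_k\alpha_k^*,\qquad e_k(u)=E_k^*-\int\chi_k\,\en(u^*).
\]
\item For each $k$, $\|\eps\|_\sol=o(\la)$, $b=c_2a^2+o(\la)$, $\nu=O(\la)$ and
\begin{equation}\label{law}
\big(\la^{\frac52}\big)'=\frac{5\alpha}{2m_0}+O\big(\la^{\frac12}\big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. We claim that $\int^T\la_k^{-3}\|q_k\|_\sol^2\,dt<\infty$.}
Fix $k$ and set $\cT=\cT_+(q)+\cT_-(q)$. Time integrals are taken in the variable $s$, over an interval corresponding to $[t_1,t_2]$, where $t_1$ is close to $T$. The constants do not depend on $t_2<T$.

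Let $\varphi(y)=\psi(y-L)-\psi(-y-L)$. Then $|\varphi'''|\leq\frac14\varphi'$, $\varphi'$ is comparable to $e^{-||y|-L|/2}$, and $\varphi^2\lesssim e^{(|y|-L)/2}\varphi'$. By \eqref{eq:q} and Kato's identity,
\begin{align*}
\frac d{ds}\int q^2\varphi\chi_k={}&\int\chi_k\Big(-3q_y^2\varphi'+q^2\big(\varphi'''-(1+\nu+\mu y)\varphi'\big)+\frac53q^6\varphi'+2Gq\varphi\Big)\\
&+O\big(\la^3(1+\|r_x\|^2)\big),
\end{align*}
where the last term contains the derivatives of $\chi_k$. It is integrable in $s$ by \eqref{int}. We use $|\mu y|\leq\frac18+2\mu^2y^2$, $\|q\|_{L^\infty}\lesssim\delta$, the Cauchy-Schwarz inequality for $Gq\varphi$, and the bound on the mass. This gives
\begin{equation}\label{T}
\int\cT\,ds\leq C_*+Ce^{-\frac L2}\int\|q\|_\sol^2\,ds .
\end{equation}
On $\Omega$, $q$ solves \eqref{lin} with $\vec n=(\mu,\nu)$ and $\|F\|_{L^2(\Omega)}\ls\delta\|q\|_\sol$. Let $\Xi(y)=\int_0^y\Lambda Q$. As in \cite{MM00}, we use a primitive of $\Lambda Q$ as a test function, and we set $j_0=(q,\phi_LQ)$ and $j_1=(q,\phi_L\Xi)$. Since $\cL\Xi'=-2Q$ and $(\Lambda Q,\Xi)=(Q',\Xi)=0$,
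\[
|\partial_sj_1-2j_0|\lesssim\cT^{\frac12}+e^{-L}\|q\|_\sol,\qquad|\partial_sj_0|\lesssim e^{-L}\big(\cT^{\frac12}+\|q\|_\sol\big),\qquad|j_1|\lesssim e^{\frac L2}\|q\|_\sol .
\]
Thus $\partial_s(j_0j_1)\geq j_0^2-C\cT-Ce^{-L/2}\|q\|_\sol^2$, and $\int j_0^2\,ds$ also satisfies the bound \eqref{T}. Proposition~\ref{pr:inner} now yields
\[
\int\|q\|_\sol^2\,ds\leq C_*+Ce^{-\frac L4}\int\|q\|_\sol^2\,ds,
\]
which proves the claim for $L$ large. In particular,
\begin{equation}\label{Gamma}
\Gamma_1:=\Gamma+\sum_k\la_k^{-3}p_k^2\quad\mbox{is integrable up to $T$.}
\end{equation}

\emph{Step 2. Proof of \textnormal{(i)}.}
Take $\Phi'=\frac18\sech x$. We have $r_t+r_{xxx}+(r^5)_x=\cG$, where $\cG\simeq\sum_k\iota_k\chi_k\la_k^{-7/2}G_k(y_k)$. Integrating by parts, we find
\begin{align*}
\cE:={}&10\int r^4\rho(\rho\Theta)_x-\frac13\frac d{dt}\int r^6\Theta\\
={}&10\int r^4(\rho\rho_x-r_xr_{xx})\Theta+\int\big(10r^4\rho^2-2r^5r_{xx}-r^{10}\big)\Theta_x-\frac13\int r^6\Theta_t-2\int r^5\cG\Theta .
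\end{align*}
Recall that $r_x-\rho\simeq\sum_k\iota_k\chi_k\la_k^{-3/2}V_k'(y_k)$, where $V_k'$ and $V_k''$ are $O(p_ke^{-3|y|/4})$. Set $\cP_k=p_k^2+\la_k^2\cK_k+\la_k^3$. By \eqref{epsK},
\[
\mu_k^2+\|G_k\|_\src^2+\sum_{i=0}^2\int|\partial_y^ir^{[k]}|^2\psi_L'\ls\cP_k .
\]
In $\cE$, the terms involving $r_x-\rho$, $\cG$ or $\psi_L'(y_k)$ are localized near one bubble. In each of them, we bound four factors $r$ in $L^\infty$ and use the Cauchy-Schwarz inequality. For $r^{10}$ we also use $\la_k^2\|r\|_{L^\infty}^4\leq1$, and for $\Theta_t$ we treat $\mu_ky_k$ as before. The remaining terms contain $\Phi'$, and they are bounded by $\int\rho_x^2\Phi'+C_*\|r\|_{L^\infty}^4X$. Thus
\[
|\cE|\leq\int\rho_x^2\Phi'+C_*\|r\|_{L^\infty}^4\Big(X+\sum_k\la_k^{-3}\cP_k\Big).
\]
Since $\|r\|_{L^\infty}^4\ls X$ and $\la_k^2\|r\|_{L^\infty}^4\leq\delta^4$, we obtain near $T$
\[
|\cE|\leq\int\rho_x^2\Phi'+\frac1{32}\sum_k\la_k^{-3}\cK_k+C_*\Gamma_1X .
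\]
By \eqref{r6}, \eqref{H} and Lemma~\ref{le:static} (i), we have $\frac13\int r^6\Theta\leq\frac12\|\rho\|^2+C_*$. This fixes $\delta_0$ in terms of $K$, $d$ and the mass only. Set $\bar X=X+\sum_k|E_k|$. Proposition~\ref{pr:main} with $\rho_0=0$ and Lemma~\ref{le:static} (ii)-(iii) give
\[
\bar X(t_2)+\int_{t_1}^{t_2}\Big(\int\rho_x^2\Phi'+\sum_k\la_k^{-5}g_k^2\Big)dt\ls\bar X(t_1)+\int_{t_1}^{t_2}\Gamma_1\bar X\,dt .
\]
Part (i) follows from \eqref{Gamma} and Gronwall's lemma.

\emph{Step 3. Proof of \textnormal{(ii)} and \textnormal{(iii)}.}
The convergence of $E_k$ follows from Lemma~\ref{le:static} (iii). That of $\alpha$ follows from
\begin{equation}\label{alpha}
\int|\alpha'|\,dt\leq\Big(\int\la^{-5}g^2dt\Big)^{\frac12}\Big(\int\la^{-2}dt\Big)^{\frac12}.
\end{equation}
Now take $\Phi$ from Lemma~\ref{le:static} (iv). We apply \eqref{outer} and \eqref{f0} to $\rho(t)-e^{-(t-t_1)\partial_x^3}\rho(t_1)$, with $f_0=-5r^4\rho$. By \eqref{src} and (i), the $L^2$ norm of this function tends to $0$ as $t_1\uparrow T$, uniformly in $t\in[t_1,T)$. Hence $\rho(t)$ converges in $L^2$. The same argument applies to $r$, with $f_0=-r^5$ and Step 1.

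Since $\rho$ converges in $L^2$, \eqref{epsK} gives $\|\eps\|_\sol=o(\la)$. Part (iii) then follows from Lemma~\ref{le:static} (i)-(ii). The function $\bar r$ of \eqref{rbar} converges to $u^*$ in $L^2$, its piecewise derivative converges to $\rho^*$, and
\[
\bar r(t,\sigma_k^\pm)=\iota_k\big(\pm\alpha_k+\beta_k+\la_k^{-\frac12}\eps_k(0)\big)\to\pm\iota_k\alpha_k^* .
\]
This identifies $u^*$. Finally, $u(t)\to u^*$ in $H^1$ away from the points $x_k$, which gives the value of $e_k(u)$.
\end{proof}

\section{Construction of the solution}\label{S:5}

In this section and the next one, we work with emerging solutions and $T=0$. The class $\cR$ is preserved by reflection. Given $u^*\in\cR$ with piecewise derivative $\rho^*$, and given $e_1,\dots,e_K$, we define $\iota_k$, $\alpha_k^*>0$, $\ell_k$ and $E_k^*$ by
\[
u^*(x_k^\pm)=\pm\iota_k\alpha_k^*,\qquad\ell_k^{\frac52}=\frac{5\alpha_k^*}{2m_0},\qquad E_k^*=e_k+\int\chi_k\,\en(u^*).
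\]

\begin{proposition}\label{pr:exist}
There exists an emerging $K$-bubble solution with residue $u^*$ and bubble energies $e_1,\dots,e_K$.
\end{proposition}

\begin{proof}
\emph{Definition of a sequence of solutions.}
Let $t_n\downarrow0$. At time $t_n$, we choose $\la_k=\ell_kt_n^{2/5}$, $\sigma_k=x_k$ and $\alpha_k=\alpha_k^*$. The function
\[
v=u^*-\sum_k\iota_k\alpha_k^*\chi_k\sign(x-x_k)
\]
belongs to $H^1(\RR)$ and vanishes at each $x_k$. Hence there exist $v_n\to v$ in $H^1$ such that $v_n=0$ on the intervals $x_k+\la_k\Omega$. Let $u_n$ be the solution of \eqref{gkdv} with
\[
u_n(t_n)=v_n+\sum_k\chi_kU_k .
\]
For $b_k=O(\la_k)$ and $n$ large, \eqref{regime} and \eqref{ortho} hold at $t_n$, with $\eps_k=0$ on $\Omega$. The quantity $E_k(t_n)$ depends continuously on $b_k$ and does not depend on the other $b_j$. By \eqref{energy} and the intermediate value theorem, we can choose $b_k=O(\la_k)$ such that $E_k(t_n)=E_k^*$. Then $r_n(t_n)\to u^*$ and $\rho_n(t_n)\to\rho^*$ in $L^2$.

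\emph{Bootstrap.}
Let $M_1$ be large and $t_0$ small. Consider the maximal subinterval of $[t_n,t_0]$ starting at $t_n$ on which $u_n$ is in the bubbling regime and
\begin{equation}\label{BS}
X+\sum_k|E_k|\leq M_1,\qquad\tfrac12\ell_kt^{\frac25}\leq\la_k\leq2\ell_kt^{\frac25}.
\end{equation}
On this interval, Lemma~\ref{le:static} bounds
\[
\|r\|_{L^\infty},\qquad\la^{-\frac12}p,\qquad\la^{-1}|b|,\qquad\la^{-1}|\vec m|,\qquad t^{\frac45}\Gamma,\qquad t^{\frac45}\la^{-5}\omega^2
\]
by $C_*(M_1)$. We use Proposition~\ref{pr:main} with the weight $\Phi$ of Lemma~\ref{le:static} (iv), together with \eqref{f0} and Lemma~\ref{le:static} (iii). For any $\rho_0\in\cC_c^\infty$, we obtain
\begin{multline}\label{unif}
\|\rho_n(t)-\rho^*\|^2+\sum_k|E_k(t)-E_k^*|+\sum_k\int_{t_n}^t\la_k^{-5}g_k^2\,dt'\\
\leq C_*\|\rho^*-\rho_0\|^2+o_n(1)+C_*(M_1,\rho_0)\,t^{\frac15},
\end{multline}
where the first constant is independent of $M_1$, and $o_n(1)\to0$ as $n\to\infty$.

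Taking $\rho_0=0$, we fix $M_1$ and then $t_0$ so that the first bound in \eqref{BS} is strictly improved. By \eqref{alpha}, $\alpha_k=\alpha_k^*+O(t^{1/10})$. Formula \eqref{law} holds because $\vec m=O(\la)$, and it gives $\la_k=\ell_kt^{2/5}(1+O(t^{1/10}))$. Moreover, $\sigma_k-x_k=O(t^{1/5})$ and $\|r_x\|=O(t^{-1/5})$. So the second bound in \eqref{BS} and the bound in \eqref{regime} are also strictly improved for $t_0$ small. Therefore $u_n$ exists and satisfies these estimates on $[t_n,t_0]$, with $t_0$ independent of $n$. Applying Proposition~\ref{pr:outer} to $r_n$ as in Step 3 above, we also find
\begin{equation}\label{rn}
\big\|r_n(t)-e^{-(t-t_n)\partial_x^3}r_n(t_n)\big\|^2\ls t^{\frac15}.
\end{equation}

\emph{Compactness.}
Let $\theta$ be a smooth function vanishing on $[-1,1]$ and equal to $1$ outside $[-2,2]$. By Kato's identity, $|\frac d{dt}\int u_n^2\,\theta(x/R)|\ls1/R$ for $R$ large. Hence $u_n(t_0)$ is tight in $L^2$. As it is bounded in $H^1$, a subsequence converges in $H^{1/2}$.

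By the local theory and the uniform $H^1$ bounds on compact subsets of $(0,t_0]$, the $H^1$ solution $u$ issued from the limit exists on $(0,t_0]$. Moreover, $u_n(t)\to u(t)$ strongly in $H^{1/2}$ and weakly in $H^1$. After extraction, the parameters converge locally uniformly. By \eqref{rn},
\[
\|r(t)-e^{-t\partial_x^3}u^*\|^2\ls t^{\frac15},
\]
so that $u$ is an emerging $K$-bubble solution with residue $u^*$.

It remains to identify the energies. Let $\varpi(t)$ be the upper limit, as $n\to\infty$, of the first two terms in \eqref{unif}. Since $\rho_0$ is arbitrary, $\varpi(t)\to0$ as $t\downarrow0$. By weak convergence, $\|\rho(t)-\rho^*\|^2\leq\varpi(t)$ and
\[
\int\chi_k\big(\en(u_n(t))-\en(u(t))\big)=\frac12\int\chi_k\big(\rho_n(t)-\rho(t)\big)^2+o_n(1).
\]
Thus $\int\chi_k\,\en(u(t))=E_k^*+O(\varpi(t))$, which gives $e_k(u)=e_k$.
\end{proof}

\section{Uniqueness}\label{S:6}

\begin{proposition}\label{pr:uniq}
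Two emerging $K$-bubble solutions $u$, $\tilde u$ with the same residue $u^*\in\cR$ and the same bubble energies coincide near $t=0$.
\end{proposition}

We apply Lemma~\ref{le:H} and Proposition~\ref{pr:class} to the reflected solutions, and we reflect the decompositions back. This changes $a$ into $-a$ and moves the window to the left of the soliton. The position of the window is not used below. The relations $(\eps,Z_j)=0$ and the identities \eqref{munu}, \eqref{Psi}, \eqref{eq:eps} are preserved.

Thus, for both solutions, the conclusions of Proposition~\ref{pr:class} hold as $t\downarrow0$, with the same limits $\alpha_k^*>0$, $\rho^*$, $E_k^*$ and the same signs. In particular, using \eqref{alpha},
\begin{equation}\label{apriori}
\la_k\sim\ell_kt^{\frac25},\qquad\sigma_k-x_k\sim5\ell_k^{-2}t^{\frac15},\qquad\alpha_k-\alpha_k^*=O(t^{\frac1{10}}),\qquad\Gamma=O(t^{-\frac45}).
\end{equation}
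Objects related to $\tilde u$ carry a tilde. For each $k$, we set
\[
\xi=\frac{\tilde\sigma-\sigma}\la,\qquad\vartheta=\log\frac{\tilde\la}\la,\qquad\Delta=|\xi|+\la^{-\frac12}|\vartheta| .
\]

\subsection{The residue determines the position of the bubbles}

\begin{lemma}\label{le:Delta}
For each $k$, $\Delta(t)\to0$ as $t\downarrow0$.
\end{lemma}

\begin{proof}
To simplify the notation, assume $x_k=0$ and $\iota_k=1$. For $\sigma<x<d$, the function \eqref{rbar} is $\bar r=\alpha+\beta+\la^{-1/2}\eps(y)$, and $\bar r_x=\rho$. By \eqref{Psi} and \eqref{eq:eps}, since $A-1$ and $B-1$ decay on the right and $\int_Yq^4|\eps_y|=O(\la^{5/2})$,
\[
\|\bar r_t+\bar r_{xxx}\|_{L^1(\sigma,d)}\ls\la^{-\frac52}g .
\]
Moreover, $\int_0^\tau\la^{-5/2}g\,dt=o(\tau^{1/2})$ by Proposition~\ref{pr:class} (i).

Fix $\tau>0$ small and let $l=\tau^{2/5}$. Let $\theta$ be smooth and nondecreasing, with $\theta=0$ on $\RR_-$ and $\theta=1$ on $[1,\infty)$. For $0<t\leq\tau$, set
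\[
\theta_t(x)=\theta\Big(\frac{x-\sigma(t)}l\Big)-\theta\Big(\frac{x-\sigma(\tau)}l\Big).
\]
Then
\[
\frac d{dt}\int\bar r\,\theta_t=-\frac{\sigma'}l\int\bar r\,\theta'\Big(\frac{x-\sigma}l\Big)-\int\rho\,\partial_x^2\theta_t+O\big(\la^{-\frac52}g\big).
\]
Since $\rho(t)$ converges in $L^2$, its norm on $(0,\sigma(\tau)+l)$ tends to $0$ with $\tau$, uniformly in $t\leq\tau$. Hence the second term is $o(l^{-3/2})$. Using also $\eps(0)=o(\la)$, the first term is $-\sigma'(\alpha+\beta+o(l^{1/2}))$. At the endpoints, $\theta_\tau=0$ and $\int\bar r\,\theta_t\to\int_0^{\sigma(\tau)}u^*+o(l)$ as $t\downarrow0$. Integrating, we obtain
\[
\int_0^\tau(\alpha+\beta)\sigma'\,dt=\int_0^{\sigma(\tau)}u^*+o(\tau^{\frac25}).
\]
On the other hand, since $\nu=O(\la)$,
\[
\big(\la^{\frac12}\big)'=\frac{\alpha\sigma'}{2m_0}+O\big(\la^{-1}+\la^{-\frac52}g\big).
\]
By Proposition~\ref{pr:class} (iii), $\beta=c_3\sigma+o(\sigma)$ with $c_3=c_2(\alpha^*)^3/(2m_0)$. Therefore
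\[
\la^{\frac12}=\mathfrak h(\sigma)+o(\sigma^2),\qquad\mathfrak h(x)=\frac1{2m_0}\Big(\int_0^xu^*-\frac{c_3}2x^2\Big).
\]
As $dt=\la^2(1+\nu)^{-1}d\sigma$, it follows that $t=\int_0^{\sigma(t)}\mathfrak h^4+o(\sigma^6)$.

The function $\mathfrak h$ is the same for both solutions. It is Lipschitz near $0$ and equivalent to $\alpha^*x/(2m_0)$. Hence $\tilde\sigma-\sigma=o(\sigma^2)$, and then $\tilde\la^{1/2}-\la^{1/2}=o(\sigma^2)$. This proves the lemma, since $\sigma^2$ is comparable to $\la$.
\end{proof}

\subsection{Equation of the difference}
We compare the two solutions in the variables $(s,y)$ of $u$. Let $\cS f(y)=e^{-\vartheta/2}f(e^{-\vartheta}(y-\xi))$. To the second bubble, we attach a profile whose steps have the \emph{same} heights $\alpha,\beta$ as for the first one:
\[
\hat a=e^{\frac\vartheta2}a,\qquad\hat b=e^{\frac\vartheta2}b,\qquad\hat V=\hat aA+\hat bB+\hat a^2D,\qquad\hat U^{[k]}=\hat W=\cS(Q+\hat V).
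\]
The limits of $\hat W$ and $W$ at $\pm\infty$ agree. Thus $\hat W-W$ and its derivatives are $O(\Delta e^{-3|y|/4})$. Define
\[
z=\tilde u-u-\sum_k\chi_k(\hat U_k-U_k),\qquad\tilde u^{[k]}=\hat W+\eps+\eta\quad\mbox{on $Y$,}\qquad\hat\eps=\tilde q-\hat V=\cS^{-1}(\eps+\eta).
\]
On $Y$, $\eta\simeq z^{[k]}$. In this section, every negligible term carries a factor $\Delta$ or is linear in the difference, so that it is absorbed by the bounds below.

Since $\cS\hat V-V=O(\la^{1/2}\Delta e^{-3|y|/4})$, we have $|z|\ls|r|+|\tilde r|+\sum_k\mathbf 1_{J_k}$, and $\|z(t)\|\to0$. Next,
\[
z_x\simeq\tilde\rho-\rho+\sum_k\chi_k\partial_x(\tilde U_k-\hat U_k),
\]
and $\tilde b-\hat b=o(\la)$ by Proposition~\ref{pr:class} (iii). Hence
\begin{equation}\label{zx}
\|z_x\|\ls o(1)+\sum_k\la_k^{-1}|\tilde a_k-\hat a_k|\ls t^{-\frac1{10}},
\end{equation}
by \eqref{apriori}. On $(-1,1)$, we have $\hat\eps-\tilde\eps=(\tilde a-\hat a)A+o(\la)$, so that also
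\begin{equation}\label{zx2}
\|z_x\|\ls o(1)+\sum_k\la_k^{-1}\|\eta_k\|_\sol .
\end{equation}
We will estimate the two quantities
\begin{gather*}
\cN(t)^2=\sum_k\int_0^t\la_k^{-3}\big(\|\eta_k\|_\sol^2+\Delta_k^2g_k^2\big)dt',\\
\bar R(t)=\sup_{0<t'\leq t}(t')^{\frac1{10}}R(t'),\qquad\mbox{where}\quad R=\|z_x\|+\sum_k|\tilde E_k-E_k| .
\end{gather*}
They are finite and nondecreasing, by \eqref{zx} and $\|\eta\|_\sol=O(\la^{1/2})$. Let
\[
\vec n=\Big(\tilde\mu-\frac{\hat a}{m_0},\ \tilde\nu-c_1\hat a^2\Big)-\vec m .
\]

\begin{lemma}\label{le:diff}
For $t$ small, the following hold.
\begin{enumerate}
\item $|\vec n|\leq C\|\eta\|_\sol+C_*\Delta g$ and $|(\eta,Z_j)|\ls\Delta(\|\eta\|_\sol+g)$.
\item $\Delta\ls t^{-\frac3{10}}\cN$ and $\int_0^t\la^{-3}\Delta^2g^2\,dt'\ls t^{\frac15}\cN^2$.
\item On $\Omega$, $\eta$ solves \eqref{lin} with $\|F\|_{L^2(\Omega)}\leq o(1)\|\eta\|_\sol+C_*\Delta g$. Moreover,
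\[
z_t+z_{xxx}=-\partial_xH_0+\sum_k\iota_k\la_k^{-\frac72}S_k(y_k),\qquad H_0=\tilde r^5-(\tilde r-z)^5,
\]
where $S_k$ is supported in $Y_k$ and $\|S_k\|_\src\leq C\|\eta_k\|_\sol+C_*\Delta_kg_k$.
\item $|(\eta,\phi_LQ)|\leq Ce^{-\frac L2}\|\eta\|_\sol+C_*\big(\Delta g+\la^2(1+R)R+\la^2\|z\|\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We subtract the identities \eqref{munu} for $q=V+\eps$ and $\tilde q=\hat V+\hat\eps$. Both functions are $O(\la^{1/2})$ in $L^\infty$. We obtain $|\vec n|\leq C\|\hat\eps-\eps\|_{L^2(-1,1)}+C_*\la|\vartheta|$. Now
\[
\|\hat\eps-\eps\|_{L^2(-1,1)}\lesssim\|\eta\|_\sol+\Delta\|\eps\|_\sol,\qquad\la|\vartheta|\leq\la^{\frac32}\Delta\leq\Delta g .
\]
The second bound follows from $(\eps,Z_j)=0$ and $(\eps+\eta,\cS Z_j)=(\hat\eps,Z_j)=0$.

(ii) We have
\[
\big(\la^{\frac52}\big)'=\frac52\Big(\frac\alpha{m_0}+\la^{-\frac12}m_1\Big),\qquad\big(\tilde\la^{\frac52}\big)'=\frac52\Big(\frac\alpha{m_0}+\tilde\la^{-\frac12}(m_1+n_1)\Big).
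\]
By (i) and the Cauchy-Schwarz inequality,
\[
|\vartheta|\ls\frac1t\int_0^t\la^{-\frac12}\big(\|\eta\|_\sol+\Delta g\big)dt'\ls t^{-\frac1{10}}\cN .
\]
Next, $|\tilde\sigma'-\sigma'|\ls\la^{-2}(|\vartheta|+|\vec n|)$ gives $|\tilde\sigma-\sigma|\ls t^{1/10}\cN$. This proves the bound on $\Delta$. The second bound follows, since $\la^2\Delta^2\ls t^{1/5}\cN^2$ and $\la^{-5}g^2$ is integrable.

(iii) We have $\cA\hat W+(\hat W^5)_y=e^{-3\vartheta}\cS\hat\Psi$, where $\hat\Psi$ is the expression \eqref{Psi} evaluated at
\[
\big(\hat a,\ \hat b,\ e^{\frac72\vartheta}\dot a,\ e^{\frac72\vartheta}\dot b,\ \vec m+\vec n\big).
\]
Again, the limits of $e^{-3\vartheta}\cS\hat\Psi$ and $\Psi$ at $\pm\infty$ agree. By the structure of $\Psi_1$,
\[
e^{-3\vartheta}\cS\hat\Psi-\Psi=-n_1\Lambda Q-n_2Q'+O\Big(e^{-\frac34|y|}\big(\Delta g+(\Delta+\la^{\frac12})|\vec n|\big)\Big).
\]
The equation of $\eta$ on $Y$ is
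\[
\cA\eta+\partial_y(H_1+H_2)=\Psi-e^{-3\vartheta}\cS\hat\Psi,
\]
where
\[
H_1=(\hat W+\eps+\eta)^5-(\hat W+\eps)^5,\qquad H_2=(\hat W+\eps)^5-\hat W^5-(W+\eps)^5+W^5 .
\]
The polynomial $H_2$ is divisible by $(\hat W-W)\eps$, so that $\|\partial_yH_2\|_\src\lesssim\Delta\|\eps\|_\sol$. On $\Omega$, we have $\|H_1-5Q^4\eta\|_{H^1(\Omega)}\leq o(1)\|\eta\|_\sol$, which gives the first statement.

On $Y$, the difference between $H_1$ and the rescaled version of $H_0$ is, up to negligible terms, the product of $(\cS Q)\eta$ by a polynomial in $\cS Q$, $\tilde r^{[k]}$ and $\eta$. The last two functions are $o(1)$ in $L^\infty(Y)$, and their derivatives are $o(1)$ in $L^2(Y)$. Using $\|e^{-|y|/2}\eta\|_{L^\infty(Y)}\lesssim\|\eta\|_\sol$, the $\src$ norm of the derivative of this product is at most $C\|\eta\|_\sol$. Outside the intervals $J_k$, we have $z=\tilde u-u$ and $H_0=\tilde u^5-u^5$. This proves the second statement.

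(iv) Let $\mathsf E(f)=\int\chi_k(\frac12f_y^2-\frac16f^6)\,dy$, so that
\[
\la^2(\tilde E_k-E_k)=\mathsf E(\hat W+\eps+\eta)-\mathsf E(W+\eps).
\]
We split this difference into three parts. First, we use
\[
\|\eps_y\|_{L^2(Y)}\ls\la,\qquad\|\eta_y\|_{L^2(Y)}\simeq\la\|z_x\|_{L^2(J_k)},\qquad|Y|\ls\la^{-1},
\]
and the fact that $\hat W+\eps$ and $\hat W+\eps+\eta$ are both equal to $\cS Q+O(\la^{1/2})$ on $Y$. We obtain
\[
\big|\mathsf E(\hat W+\eps+\eta)-\mathsf E(\hat W+\eps)+(\eta,Q)\big|\ls(\Delta+\la^{\frac12})\|\eta\|_\sol+\la^2\big((1+R)R+\|z\|\big)+\Delta g .
\]
Second, as for $H_2$,
\[
\big|\mathsf E(\hat W+\eps)-\mathsf E(\hat W)-\mathsf E(W+\eps)+\mathsf E(W)\big|\lesssim\Delta\|\eps\|_\sol .
\]
Third,
\[
\int\chi_k\,\en(U)\simeq\la^{-2}\cP(a,b)-\frac16\int\chi_k\big(\alpha\sign(x-\sigma)+\beta\big)^6dx,
\]
where $\cP$ is a fixed polynomial. It has no constant term and no term linear in $a$, because $E(Q)=(A,Q)=0$. Each of its monomials is thus $O(\la)$. The same formula holds for $\hat U$, with $(\tilde\la,\tilde\sigma,\hat a,\hat b)$ and the same $\alpha,\beta$. Therefore
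\[
|\mathsf E(\hat W)-\mathsf E(W)|\ls\la|\vartheta|+\la^3|\xi|\ls\Delta g .
\]
Since $|(\eta,(1-\phi_L)Q)|\lesssim e^{-L/2}\|\eta\|_\sol$, these three bounds prove (iv).
\end{proof}

\subsection{Closing the estimates}

\begin{proof}[Proof of Proposition~\ref{pr:uniq}]
By Lemma~\ref{le:static} (iv), we choose an admissible $\Phi$ such that $r^4+\tilde r^4+z^4\ls\Phi'$. Set $\bar z(t)=\sup_{(0,t]}\|z\|$.

\emph{Estimate in $L^2$.}
We have $\int H_0^2/\Phi'\ls\|z\|^2$ and $\|z(t)\|\to0$ as $t\downarrow0$. By Proposition~\ref{pr:outer} and Lemma~\ref{le:diff} (ii)-(iii),
\[
\|z(t)\|^2+\sum_kN^k\int_0^t\la_k^{-3}\cK(\eta_k)\leq C\sum_kN^k\int_0^t\la_k^{-3}\|\eta_k\|_\sol^2+C_*t^{\frac15}(\cN^2+\bar z^2).
\]
By Proposition~\ref{pr:inner}, \eqref{gain} and Lemma~\ref{le:diff}, for $L$ large and $t$ small,
\[
\int_0^t\la_k^{-3}\|\eta_k\|_\sol^2\leq CLe^{-2\kappa L}\int_0^t\la_k^{-3}\cK(\eta_k)+C_*t^{\frac15}(\cN^2+\bar z^2)+C_*\int_0^t\la_k(1+R)^2R^2 .
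\]
The two constants $C$ are universal, so these inequalities can be combined for $L$ large. This is the last condition on $L$. By \eqref{zx}, $\la_k(1+R)^2R^2\ls\bar R^2$. Thus, for $t$ small,
\begin{equation}\label{L2}
\bar z(t)^2+\cN(t)^2\ls t\bar R(t)^2 .
\end{equation}
Summing over dyadic time intervals, we deduce that
\begin{equation}\label{dyadic}
\sum_k\int_0^t\la_k^{-5}\big(\|\eta_k\|_\sol^2+\Delta_k^2g_k^2\big)dt'\ls t^{\frac15}\bar R(t)^2 .
\end{equation}

\emph{Estimate in $\dot H^1$.}
The function $\la_k^{-3}$ is not integrable at $0$. Hence \eqref{dyadic} and \eqref{zx2} provide times $t_n\downarrow0$ such that $\|z_x(t_n)\|\to0$. We apply Proposition~\ref{pr:outer} to $z_x$ on $[t_n,t]$, with $f_k=\la_k^{-1}S_k$ and $f_0=-\partial_xH_0$. Since $\|\tilde r_x\|^2\ls t^{-2/5}$,
\[
\int\frac{f_0^2}{\Phi'}\ls\|z_x\|^2+\|z\|_{L^\infty}^2\|\tilde r_x\|^2\ls t^{-\frac25}\|z\|_{H^1}^2 .
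\]
By Gronwall's lemma, \eqref{L2} and \eqref{dyadic}, letting $n\to\infty$, we obtain
\[
\|z_x(t)\|^2+\int_0^t\int z_{xx}^2\Phi'\ls t^{\frac15}\bar R(t)^2 .
\]

\emph{Estimate of the energies.}
Let $\Sigma$ be the support of $\chi_k'$. By Proposition~\ref{pr:class} (i), $u$ and $\tilde u$ belong to $L^\infty_tH^1(\Sigma)\cap L^2_tH^2(\Sigma)$ near $t=0$. On $\Sigma$, we have $\tilde u-u\simeq z$. Since $\tilde E_k$ and $E_k$ have the same limit at $t=0$, formula \eqref{flux} gives
\[
|\tilde E_k(t)-E_k(t)|\ls\|\tilde u-u\|_{L^2((0,t),H^2(\Sigma))}\ls t^{\frac1{10}}\bar R(t).
\]
We have proved that $\bar R(t)\ls t^{1/5}\bar R(t)$, so that $\bar R(t)=0$ for $t$ small. By \eqref{L2} and Lemma~\ref{le:diff} (ii), $z=0$ and $\Delta_k=0$ for all $k$. Therefore $\tilde u=u$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{th:1}]
Part (i) follows from Propositions~\ref{pr:exist} and~\ref{pr:uniq} by reflection and time translation.

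Let $u$ be any $K$-bubble solution. By Lemma~\ref{le:H} and Proposition~\ref{pr:class}, the energies $e_k(u)$ exist, $u^*$ is piecewise $H^1$, and
\begin{equation}\label{final}
u^*(x_k^\pm)=\pm\iota_k\alpha_k^*,\qquad\lim_{t\uparrow T}\frac{\la_k^{5/2}}{T-t}=-\frac{5\alpha_k^*}{2m_0}.
\end{equation}
Since the scales are comparable, either all the $\alpha_k^*$ vanish or all of them are negative. In the first case, $u^*\in H^1(\RR)$ and $(T-t)^{2/5}\|u_x\|\to\infty$. In the second case, $u^*\in\cR$. This proves (iii).

When $u^*\in\cR$, \eqref{final} and $\sigma_k'\sim\la_k^{-2}$ give the signs and the asymptotics in (ii). The bounds on $r$ follow from the boundedness of $X$ and from $p_k=O(\la_k^{1/2})$. The mass identity follows from \eqref{res}. The energy identity follows from the convergence of $u(t)$ to $u^*$ in $H^1$ away from the points $x_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
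By Lemma~\ref{le:H} and Proposition~\ref{pr:class}, $u$ is a $1$-bubble solution, so Theorem~\ref{th:1} (iii) applies. The point $x_1$ is the only discontinuity of $u^*$, and $e_1=E(u)-E(u^*)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:3}]
Existence and uniqueness are given by Propositions~\ref{pr:exist} and~\ref{pr:uniq}. The emerging bubbles have the signs of $u^*(x_k^+)=-u^*(x_k^-)$. The mass, the energy and the constants $\ell_k$ are given on both sides of $T$ by the formulas of Theorem~\ref{th:1} (ii). Finally, the extended function is weakly continuous in $L^2$ at $t=T$, with value $u^*$, and $\int|u(t)|^5=O(|T-t|^{-3/5})$ is integrable in time. Hence it solves \eqref{gkdv} in the sense of distributions.
\end{proof}

\end{document}
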